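\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\rk}{rank}

\begin{document}
\title[Finite zeta values over sumsets]{Linear independence of finite zeta values\linebreak over sumsets and short intervals}
\author{Claude}
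\date{Autonomous unpublished manuscript}

\begin{abstract}
The finite zeta value $Z(k)$ is the family of residues of $B_{p-k}/k$ modulo $p$, as $p$ runs over the large primes. These values control the simplest weighted congruences for multiple harmonic sums. For odd $k$ they are expected to be algebraically independent, but the first one was shown to be non-zero only very recently. We prove a lower bound for the dimension of the rational span of the $Z(k)$ when $k$ runs over a sumset $U+V+\{0,\ldots,a-1\}$. The bound depends only on the sizes of $U$ and $V$, on $a$, and on an upper bound for the weights. It remains valid, up to a constant, on any set of primes of positive upper density. One consequence is that almost every interval $[n,n+n^{1/3+\varepsilon}]$ contains an odd $k$ for which $Z(k)$ is irrational, and in particular non-zero. Another is a power lower bound for the dimension over any dense union of such intervals.
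\end{abstract}
\maketitle

\section{Introduction}
The Bernoulli numbers $B_n$, defined by
\[
\frac{x}{e^x-1}=\sum_{n\geq0}B_n\frac{x^n}{n!},
\]
give the values of the Riemann zeta function at negative integers: $\zeta(1-n)=-B_n/n$ for $n\geq 2$. By Kummer's congruences, these values are periodic modulo a prime $p$ with period $p-1$, as long as $p-1\nmid n$. This suggests regarding
\[
\zeta\big(k-(p-1)\big)\equiv \frac{B_{p-k}}{k}\mod p
\]
as a mod $p$ version of the real number $\zeta(k)$.

The real numbers $\zeta(3),\zeta(5),\ldots$ are expected to be algebraically independent. Ball and Rivoal \cite{BR} showed that they span an infinite dimensional vector space over $\Q$, and Fischler \cite{Fis} showed that those with argument at most $s$ span a space of dimension $\gg\sqrt{s/\log s}$. This paper concerns the corresponding problem modulo $p$.

\subsection{Finite zeta values}
For an infinite set of primes $\cP$, put
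\[
\cA_\cP:=\frac{\prod_{p\in\cP}\F_p}{\bigoplus_{p\in\cP}\F_p}.
\]
This ring contains $\Q$, and we call an element outside $\Q$ \emph{irrational}. When $\cP$ is the set of all primes, we get the ring $\cA$ of Kaneko and Zagier \cite{KZ}.

\begin{definition}
For $k\geq2$, the \emph{finite zeta value} of weight $k$ is
\[
Z(k):=\left(\frac{B_{p-k}}{k}\bmod p\right)_{p\in\cP}\in\cA_\cP.
\]
For a finite set $I$ of integers $k\geq2$, we write $\delta_\cP(I)$ for the dimension of the $\Q$-span of the $Z(k)$ with $k\in I$.
\end{definition}

We have $Z(k)=0$ for even $k$. The Kaneko--Zagier conjecture matches $Z(k)\in\cA$ with the class of $\zeta(k)$ modulo $\zeta(2)$, so no other relations are expected in $\cA$.

\begin{ques}\label{qlin}
Determine the linear relations among the finite zeta values.
\end{ques}

\subsection{Weighted congruences}
Write
\[
H_{p-1}(s_1,\ldots,s_m):=\sum_{p>n_1>\ldots>n_m\geq1}\frac{1}{n_1^{s_1}\cdots n_m^{s_m}}.
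\]
Rosen \cite{Ros} calls a congruence modulo $p^n$ \emph{weighted} if it holds for all large $p$ and is a rational linear relation among the numbers $p^{s_1+\ldots+s_m}H_{p-1}(s_1,\ldots,s_m)$. He asks for a classification of weighted congruences, and conjectures that each one extends to all powers of $p$.

A classification requires ruling out unexpected congruences, and the finite zeta values are the first obstacle to this. For odd $k\geq3$ and $p>k+1$ one has (see \cite{Zha})
\begin{equation}\label{eqlow}
\begin{aligned}
H_{p-1}(k-1,1)&\equiv B_{p-k}\mod p,\\
H_{p-1}(k-1)&\equiv\frac{k-1}{k}\,pB_{p-k}\mod p^2.
\end{aligned}
\end{equation}
So already for a single harmonic sum we meet the following problem.

\begin{ques}\label{qzero}
Determine the odd integers $k$ for which $Z(k)\neq0$.
\end{ques}

\subsection{Results}
Throughout, $\cP$ is a set of primes whose upper density
\[
\varrho:=\limsup_{X\to\infty}\frac1X\sum_{p\in\cP,\ p\leq X}\log p
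\]
is positive. For the set of all primes, $\varrho=1$. Intervals are intervals of integers.

\begin{theorem}[Sumset Theorem]\label{thmain}
Let $a\geq2$ and $s$ be integers, and let $U\subset\Z_{\geq2}$ and $V\subset\Z_{\geq0}$ be non-empty sets such that
\[
I:=U+V+[0,a-1]\subset[2,s].
\]
Put $\gamma:=\varrho^2|U|/(s\log s)$. If $\gamma a^2|V|\geq324\,s$, then
\[
\delta_\cP(I)\geq\frac{1}{500}\min\left\{\gamma a,\ (\gamma^2sa)^{1/3}\right\}-2.
\]
\end{theorem}

No structure is required of $U$ or $V$. We may therefore choose $U$ so as to avoid the weights where $Z(k)$ is irrational, wherever they happen to lie. This leads to a result on Question \ref{qzero}.

\begin{theorem}[Short Interval Theorem]\label{thshort}
Let $H$ and $s$ be integers with $2\leq H\leq\sqrt s$. The number of intervals $[u,u+2H-2]\subset[2,s]$ on which every $Z(k)$ is rational is at most
\[
\frac{1296}{\varrho^2}\cdot\frac{s^2\log s}{H^3}.
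\]
Consequently, suppose $h(n)/(n\log n)^{1/3}\to\infty$. Then for all $n$ outside a set of density zero, the interval $[n,n+h(n)]$ contains an odd $k$ with $Z(k)$ irrational.
\end{theorem}

For Question \ref{qlin} we obtain the following.

\begin{theorem}\label{thunion}
For every $\eta>0$ there are constants $c,C>0$, depending only on $\eta$ and $\varrho$, with the following properties.
\begin{enumerate}
\item Let $I\subset[2,s]$ be a union of intervals, each containing at least $H$ integers. If $|I|\geq\eta s$ and $H\geq C(s\log s)^{1/3}$, then
\[
\delta_\cP(I)\geq c\,\min\left\{\frac{H}{\log s},\ \frac{(sH)^{1/3}}{(\log s)^{2/3}}\right\}.
\]
\item Let $I=U+V+[0,a-1]\subset[2,s]$, with $U\subset\Z_{\geq2}$ and $V\subset\Z_{\geq0}$. If $|U|,|V|\geq\eta s$ and $a\geq C\log s$, then $Z(k)$ is irrational for some $k\in I$.
\end{enumerate}
\end{theorem}

These theorems fall short of answering Questions \ref{qlin} and \ref{qzero}. They do not show that any prescribed $Z(k)$ is non-zero, or that a positive proportion are, and they leave Rosen's conjecture open.

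The proof constructs an integer matrix whose rank over $\Q$ is much larger than its rank modulo many primes. Sec.\ \ref{secprelim} contains three preliminary lemmas, and Sec.\ \ref{secframe} sets up the linear conditions that define the matrix. In Sec.\ \ref{secrank} we prove the two rank estimates. We compare them in Sec.\ \ref{secdet}, and deduce the theorems above in Sec.\ \ref{secapp}. The point of the construction is that a single set of conditions, imposed to remove denominators, serves all $|V|$ translates of $U$ at once, while each translate lowers the rank modulo $p$ separately.

\subsection{Recent related work}
Matsusaka \cite{Mat} proved that at least one of $Z(3)$ and $Z(5)$ is non-zero in $\cA$. Using his method, Bachmann \cite{Bac} proved that $Z(3)\neq0$. The idea of playing the size of a non-zero integer determinant against a drop in rank modulo many primes is taken from these two papers. For real zeta values, determinant methods appear in recent work of Lai \cite{Lai}, which builds on a method of Fauzan, and of Fischler, Lai, Sprang and Zudilin \cite{FLSZ}.

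Several other ingredients have classical models. Fischler \cite{Fis} uses non-explicit auxiliary functions, many shifts of the weight, a zero estimate of Shidlovskii type, and denominators whose exponential rate is only logarithmic in the weight. Theorem \ref{thzero} and Lemma \ref{lemdd} below play the roles of the last two. Sums over several dilates of the integers are used by Fischler, Sprang and Zudilin \cite{FSZ}.

\section{Alternating sums and divided differences}\label{secprelim}

\subsection{Alternating sums}
We reach the finite zeta values through the sums
\[
E_p(k):=\sum_{m=1}^{p-1}\frac{(-1)^m}{m^k}\in\F_p.
\]
The first lemma is classical.

\begin{lemma}\label{lemE}
For $k\geq2$ and $p>k+1$ we have $E_p(k)=-2(1-2^{1-k})B_{p-k}/k$ in $\F_p$.
\end{lemma}
\begin{proof}
Put $n=p-1-k$, so that $0<n<p-2$ and $\sum_{m=1}^{p-1}m^n=0$ in $\F_p$. In terms of the Bernoulli polynomials,
\[
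E_p(k)=2^{n+1}\sum_{m=1}^{(p-1)/2}m^n=2^{n+1}\,\frac{B_{n+1}(1/2)-B_{n+1}}{n+1}=(2-2^{n+2})\frac{B_{n+1}}{n+1}.
\]
Now use $n+1=p-k$ and $2^{p-1}=1$.
\end{proof}

These sums occur in the Taylor expansions at integer points of a polynomial of degree less than $p$.

\begin{lemma}\label{lemjet}
Let $k\geq2$ and $a\geq1$, and let $p>k+a$ be prime. Let $q$ be a positive odd integer prime to $p$, and put
\[
f_{q,k}(x):=\sum_{n=0}^{p-1}(-1)^n(x-n/q)^{p-1-k}\in\F_p[x].
\]
For every integer $j$ with $0\leq qj<p$ we have, modulo $(x-j)^a$,
\begin{align*}
f_{q,k}(x)\equiv{}&2\sum_{0\leq n<qj}(-1)^n\frac{j-n/q}{(x-n/q)^{k+1}}\\
&-(-1)^j\sum_{i=0}^{a-1}\binom{-k-1}{i}q^{k+i}E_p(k+i)\,(x-j)^i.
\end{align*}
\end{lemma}
\begin{proof}
Write $t=x-j$, $m=qj-n$ and $g(m)=(t+m/q)^{p-1-k}$. Modulo $t^a$ we have $g(0)\equiv0$. For $p\nmid m$, the identity $(t+m/q)^p=t^p+m/q$ gives
\[
g(m)\equiv\frac{m/q}{(t+m/q)^{k+1}}\equiv\sum_{i=0}^{a-1}\binom{-k-1}{i}\Big(\frac qm\Big)^{k+i}t^i.
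\]
Since $q$ is odd, $f_{q,k}=(-1)^j\sum_{qj-p<m\leq qj}(-1)^mg(m)$. Replacing each negative $m$ by $m+p$ fixes $g(m)$ and changes the sign $(-1)^m$. Hence
\[
(-1)^jf_{q,k}\equiv2\sum_{m=1}^{qj}(-1)^mg(m)-\sum_{m=1}^{p-1}(-1)^mg(m).
\]
Use the first expression for $g(m)$ in the first sum, and the second expression in the second sum.
\end{proof}

\subsection{Divided differences}
Let $f[x_0,\ldots,x_m]$ denote the divided difference of order $m$ of a polynomial $f$. Repeated nodes are allowed. The $i$-th Taylor coefficient at $j$ of the polynomial part of $f(x)/(x-y)^h$ is
\begin{equation}\label{eqdd}
f[\underbrace{y,\ldots,y}_{h},\underbrace{j,\ldots,j}_{i+1}].
\end{equation}
Write $d_n=\operatorname{lcm}(1,\ldots,n)$, with $d_0=1$.

\begin{lemma}\label{lemdd}
Let $0\leq i<N$, let $f(x)=\binom xi$, and let $x_0,\ldots,x_m$ be integers in $[0,2N-1]$. Then
\[
\big|f[x_0,\ldots,x_m]\big|\leq8^N
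\qquad\text{and}\qquad
f[x_0,\ldots,x_m]\prod_{\ell=1}^md_{\lfloor N/\ell\rfloor}\in\Z.
\]
\end{lemma}
\begin{proof}
The divided difference equals $f^{(m)}(\xi)/m!$ for some real $\xi$ between $0$ and $2N-1$. On the circle $|z-\xi|=1$ we have $|f(z)|\leq\binom{2N+i-1}{i}\leq8^N$. The first claim follows from Cauchy's estimate.

For the second claim, apply the Leibniz rule to the product $x(x-1)\cdots(x-i+1)$. Each term omits $m$ of the factors, and evaluates the remaining $m+1$ blocks of consecutive factors at $x_0,\ldots,x_m$ respectively. A product of $n$ consecutive integers is divisible by $n!$. So $f[x_0,\ldots,x_m]$ is an integer combination of numbers
\[
\frac{i_0!\cdots i_m!}{i!},\qquad\text{where}\quad\sum_{\nu=0}^m(i_\nu+1)=i+1.
\]
For any positive integer $b$, the identity $\lfloor n/b\rfloor+1=\lceil(n+1)/b\rceil$ and the subadditivity of the ceiling function give
\[
\lfloor i/b\rfloor-\sum_\nu\lfloor i_\nu/b\rfloor\leq\min\{m,\lfloor N/b\rfloor\}=\#\{1\leq\ell\leq m:b\leq N/\ell\}.
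\]
Summing over the powers $b>1$ of each prime, we see that $i!/(i_0!\cdots i_m!)$ divides $\prod_{\ell\leq m}d_{\lfloor N/\ell\rfloor}$.
\end{proof}

\section{Algebraic framework}\label{secframe}
Until the end of Sec.\ \ref{secdet}, we fix $a\geq2$ and non-empty sets $U\subset\Z_{\geq2}$, $V\subset\Z_{\geq0}$ with $I=U+V+[0,a-1]\subset[2,s]$. We also fix an integer $r\geq1$. The letter $q$ always runs over the $r$ odd numbers $1,3,\ldots,2r-1$, whose sum is $r^2$. Put
\[
\delta:=\delta_\cP(I),\qquad V':=V\cup(V+1),\qquad l_0:=\max V',
\]
\[
M:=sr^2+(\delta+2)a|V|,\qquad\mu:=\frac{M}{r|U|}.
\]
Note that $s\geq3$, $a\leq s$ and $\mu\geq r$. For $u\in U$ and $l\in V'$ we have $u+l+a-1\leq s+1$, and in particular $u+l\leq s$.

\subsection{Coordinates for the finite zeta values}
By Lemma \ref{lemE}, the elements $(E_p(k))_p\in\cA_\cP$ with $k\in I$ generate a free abelian group of rank $\delta$. Choose a basis $(\theta_{\nu,p})_p$, $1\leq\nu\leq\delta$. There are then integers $e_{\nu,k}$ such that, for all sufficiently large $p\in\cP$,
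\begin{equation}\label{eqcoord}
E_p(k)=\sum_{\nu=1}^\delta e_{\nu,k}\,\theta_{\nu,p}\qquad(k\in I).
\end{equation}
For $k\in U+V$ define
\[
c_{\nu,q,k}(t):=\sum_{i=0}^{a-1}\binom{-k-1}{i}q^{k+i}e_{\nu,k+i}\,t^i\in\Z[t].
\]

\subsection{Three families of linear conditions}
Let $\cE$ be the $\Q(x)$-vector space of tuples $w=(P,R)$ of rational functions $P_{q,u}$ ($u\in U$) and $R_l$ ($l\in V'$). Let $\cR\subset\cE$ be the subspace where $P=0$. To $w$ we attach the functions
\begin{align*}
G_{q,l}(x,y)&:=\sum_{u\in U}\frac{P_{q,u}(x)}{(x-y)^{u+l}},\\
\Psi_{l,j}(x)&:=R_l(x)+2\sum_q\sum_{0\leq n<qj}(-1)^nG_{q,l}(x,n/q),
\end{align*}
for $l\in V'$ and integers $j\geq0$. We call $w$ a \emph{polynomial vector} if all its entries are polynomials, and its \emph{degree} is then the largest degree of an entry. For a polynomial vector, $\Psi_{l,j}$ is regular at $x=j$.

\begin{definition}
For $j\geq0$, we consider the following conditions on a polynomial vector $w$.
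\begin{itemize}
\item[$(A_j)$] For all $q$ and all $n$ with $qj\leq n<q(j+1)$, the function $G_{q,l_0}(x,n/q)$ is a polynomial.
\item[$(B_j)$] For all $v\in V$ and $1\leq\nu\leq\delta$,
\[
\sum_{q,u}P_{q,u}(x)\,c_{\nu,q,u+v}(x-j)\equiv0\mod(x-j)^a.
\]
\item[$(C_j)$] For all $l\in V'$, we have $\Psi_{l,j}\equiv0\bmod(x-j)^a$.
\end{itemize}
\end{definition}

Condition $(A_j)$ implies that $G_{q,l}(x,n/q)$ is a polynomial for every $l\in V'$. This is how one set of conditions serves all the translates of $U$.

Each of the three conditions defines a $\Q[x]$-module. They amount to at most $sr^2$, $\delta a|V|$ and $a|V'|$ linear equations over $\Q$ respectively, hence to at most $M$ equations in total. All three hold if every entry of $w$ is divisible by $(x-j)^s$.

\subsection{The shift operator}
Define $\tau:\cE\to\cE$ by $\tau(P,R)=(\tilde P,\tilde R)$, where
\[
\tilde P_{q,u}(x):=-P_{q,u}(x+1),\qquad\tilde R_l(x):=\Psi_{l,1}(x+1).
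\]
This map is additive, and $\tau(f(x)w)=f(x+1)\tau(w)$ for $f\in\Q(x)$. Since every $q$ is odd, the functions attached to $\tau w$ are
\begin{equation}\label{eqshift}
\tilde G_{q,l}(x,y)=-G_{q,l}(x+1,y+1),\qquad\tilde\Psi_{l,j}(x)=\Psi_{l,j+1}(x+1).
\end{equation}

\begin{proposition}\label{propstable}
Let $\cS\subset\cE$ be a $\Q(x)$-subspace with $\tau\cS\subset\cS$. If $\cS\not\subset\cR$, then $\cS\supset\cR$.
\end{proposition}
\begin{proof}
A subspace of $\Q(x)^n$ that is stable under $x\mapsto x+1$ has a basis of constant vectors. Indeed, its reduced echelon basis is unique, so the entries of that basis are periodic rational functions. This remark applies to $\cS\cap\cR$, and to the image of $\cS$ under $(P,R)\mapsto P$. In particular, $\cS$ contains a vector $w=(P,R)$ in which $P$ is constant and non-zero.

Suppose $\cS\not\supset\cR$. Then there are rational numbers $\phi_l$, not all zero, such that the form $\sum_l\phi_lR_l$ vanishes on $\cS\cap\cR$. Apply this form to $w+\tau w$, which lies in $\cS\cap\cR$, and replace $x$ by $x-1$. Writing $f=\sum_l\phi_lR_l$ for the value of the form on $w$, we get
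\begin{equation}\label{eqcocycle}
f(x-1)+f(x)=-2\sum_q\sum_{0\leq n<q}(-1)^ng_q(x-n/q),
\end{equation}
where
\[
g_q(t):=\Big(\sum_l\phi_lt^{-l}\Big)\Big(\sum_uP_{q,u}t^{-u}\Big)\in t^{-1}\Q[t^{-1}].
\]
Some $g_q$ is non-zero. Let $q_0$ be the largest such $q$. Then the right side of \eqref{eqcocycle} has exactly one pole in the coset $1/q_0+\Z$.

If $f$ has no pole in this coset, neither does the left side. Otherwise, let $\alpha\leq\beta$ be the smallest and largest poles of $f$ in the coset. Then the left side has poles at both $\alpha$ and $\beta+1$. Either way we have a contradiction.
\end{proof}

\section{The rank over $\Q$ and the rank modulo $p$}\label{secrank}
Let $D$ be a positive integer, which will tend to infinity. In this section and the next, implied constants may depend on all the data of Sec.\ \ref{secframe}, but not on $D$.

\subsection{The rank over $\Q$}
\begin{theorem}\label{thzero}
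There is an integer $N$, with $\mu D<N\leq\mu D+O(1)$, that has the following property. For any classes
\[
\psi_{l,j}\in\Q[x]/(x-j)^a\qquad(l\in V',\ 0\leq j<D),
\]
there is a polynomial vector of degree less than $N$ that satisfies $(A_j)$ and $(B_j)$ for $0\leq j<D$, and for which $\Psi_{l,j}\equiv\psi_{l,j}$ for all $l$ and $j$.
\end{theorem}
\begin{proof}
Let $\cN$ be the $\Q[x]$-module of polynomial vectors satisfying $(A_j)$, $(B_j)$ and $(C_j)$ for $0\leq j<D$. Let $\cS_n\subset\cE$ be the $\Q(x)$-span of the elements of $\cN$ of degree less than $n$.

Put $N_0=\lfloor\mu D\rfloor+1$. The polynomial vectors with $R=0$ and degree less than $N_0$ form a space of dimension $r|U|N_0>MD$, so a non-zero one lies in $\cN$. Hence $\cS_{N_0}\not\subset\cR$. The spaces $\cS_n$ increase with $n$, so there is an integer $N$ with
\[
N_0\leq N\leq N_0+s\dim\cE\qquad\text{and}\qquad\cS_N=\cS_{N+s}.
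\]

Let $w\in\cN$ have degree less than $N$. By $(A_0)$, the vector $\tau w$ is polynomial of degree less than $N$. By its definition and \eqref{eqshift}, it satisfies the three conditions for $0\leq j<D-1$. Therefore $(x-D+1)^s\tau w\in\cN$, and so $\tau w\in\cS_{N+s}=\cS_N$. Thus $\cS_N$ is stable under $\tau$, and Proposition \ref{propstable} gives $\cS_N\supset\cR$.

By the Chinese remainder theorem, choose polynomials $R_l$ with $R_l\equiv\psi_{l,j}\bmod(x-j)^a$ for all $j$. The vector $w=(0,R)$ has all the required properties except perhaps the bound on the degree. Since $w\in\cS_N$, we can write $w=\sum_if_iw_i$, with $f_i\in\Q(x)$ and with $w_i\in\cN$ of degree less than $N$. Let $[f_i]$ be the polynomial part of $f_i$, and put
\[
w':=w-\sum_i[f_i]\,w_i=\sum_i\big(f_i-[f_i]\big)w_i.
\]
The first expression shows that $w'$ is a polynomial vector congruent to $w$ modulo $\cN$. The second shows that its degree is less than $N$.
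\end{proof}

From now on $N$ is the integer given by Theorem \ref{thzero}. Since $\mu\geq r$, we have $qD<2N$ for all $q$.

\begin{definition}
The polynomial vectors of degree less than $N$ have a basis consisting of the vectors with a single non-zero entry, of the form
\[
P_{q,u}=\binom{qx}{i}\qquad\text{or}\qquad R_l=\binom xi\qquad(0\leq i<N).
\]
Let $\cM$ be the rational matrix whose columns are indexed by this basis, and whose rows are the following linear forms.
\begin{itemize}
\item Type $A$: the coefficient of $(x-n/q)^{-m}$ in the Laurent expansion of $G_{q,l_0}(x,n/q)$, for each $q$, $0\leq n<qD$ and $1\leq m\leq s$.
\item Type $B$: the first $a$ Taylor coefficients at $j$ of each polynomial in $(B_j)$, for $0\leq j<D$.
\item Type $C$: the first $a$ Taylor coefficients at $j$ of the \emph{polynomial part} of $\Psi_{l,j}$, for $l\in V'$ and $0\leq j<D$.
\end{itemize}
\end{definition}

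The matrix $\cM$ has at most $MD$ rows. Let $\rho_0$ be the rank over $\Q$ of the rows of types $A$ and $B$. On the kernel of these rows, each $\Psi_{l,j}$ equals its polynomial part. So Theorem \ref{thzero} says that
\begin{equation}\label{eqrank}
\rk\cM=\rho_0+|V'|aD.
\end{equation}

\begin{proposition}\label{propheight}
Put $\Delta:=\prod_{\ell=1}^{s+1}d_{\lfloor N/\ell\rfloor}$. The matrix $\Delta\cM$ has integer entries. For large $D$, each of its minors has absolute value at most
\[
\exp\big(MDN(\log s+4)\big).
\]
\end{proposition}
\begin{proof}
The divided difference of $f(qx)$ at $x_0,\ldots,x_m$ is $q^mf[qx_0,\ldots,qx_m]$. By \eqref{eqdd}, each entry of $\cM$ is therefore an integer combination of divided differences of some $\binom xi$. These have order at most $s+1$ and integer nodes in $[0,2N-1]$, and the absolute values of the coefficients in the combination have sum $O(D)$. By Lemma \ref{lemdd}, the entries of $\Delta\cM$ are integers of size $O(D\,8^N\Delta)$.

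By the prime number theorem,
\[
\lim_{D\to\infty}\frac{\log(8^N\Delta)}{N}=\log8+\sum_{\ell=1}^{s+1}\frac1\ell<\log s+4.
\]
A minor has order at most $MD$, so the claim follows from Hadamard's inequality.
\end{proof}

\subsection{The rank modulo $p$}
\begin{theorem}\label{thmodp}
For large $D$ and every $p\in\cP$ with $p>2N$, the rank of $\Delta\cM$ modulo $p$ is at most
\[
\rk\cM-|V|(aD-N-p).
\]
\end{theorem}
\begin{proof}
For large $D$, every such $p$ exceeds $s+1$ and satisfies \eqref{eqcoord}. Also $p>qD$ for all $q$, and $p\nmid\Delta$, and our basis vectors are $p$-integral. The rows of $\cM$ are defined using Taylor expansions and division by monic $p$-integral polynomials. They therefore reduce to the linear forms defined in the same way over $\F_p$.

The rows of types $A$ and $B$ have rank at most $\rho_0$ modulo $p$. Let $K$ be their kernel over $\F_p$. The rows of type $C$ define a map
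\[
\lambda:K\longrightarrow\bigoplus_{l\in V'}\bigoplus_{0\leq j<D}\F_p[x]/(x-j)^a,\qquad w\longmapsto(\Psi_{l,j}),
\]
because the $\Psi_{l,j}$ are polynomials for $w\in K$. By \eqref{eqrank}, it suffices to show that $\lambda(K)$ has codimension at least $|V|(aD-N-p)$.

For $w\in K$ and $v\in V$, put
\[
F_v:=R_v+(x^p-x)R_{v+1}+\sum_{q,u}P_{q,u}\,f_{q,u+v}\in\F_p[x].
\]
This polynomial has degree less than $p+N$. We expand it modulo $(x-j)^a$, for $0\leq j<D$, using Lemma \ref{lemjet}. By \eqref{eqcoord}, the terms involving the sums $E_p(k)$ add up to
\[
-(-1)^j\sum_\nu\theta_{\nu,p}\sum_{q,u}P_{q,u}(x)\,c_{\nu,q,u+v}(x-j),
\]
which vanishes modulo $(x-j)^a$ by the rows of type $B$. We also have $x^p-x\equiv-(x-j)$ and $j-n/q=(x-n/q)-(x-j)$. Hence, modulo $(x-j)^a$,
\begin{align*}
F_v&\equiv R_v-(x-j)R_{v+1}+2\sum_q\sum_{0\leq n<qj}(-1)^n(j-n/q)\,G_{q,v+1}(x,n/q)\\
&=\Psi_{v,j}-(x-j)\Psi_{v+1,j}.
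\end{align*}

Consider the map
\[
\pi:(\psi_{l,j})_{l\in V',\,j}\longmapsto\big(\psi_{v,j}-(x-j)\psi_{v+1,j}\big)_{v\in V,\,j}.
\]
Its target has dimension $|V|aD$. It is surjective, as one sees by solving for $\psi_{v,j}$ in decreasing order of $v$. We have just shown that $\pi\lambda(w)$ is the collection of residues of $|V|$ polynomials of degree less than $p+N$. So $\pi\lambda(K)$ has codimension at least $|V|(aD-N-p)$, and the same is then true of $\lambda(K)$.
\end{proof}

\section{The determinant inequality}\label{secdet}
We now compare the two ranks.

\begin{proposition}\label{propmain}
With the notation of Sec.\ \ref{secframe}, for every integer $r\geq1$,
\[
\delta_\cP(I)+2\geq\frac\varrho9\sqrt{\frac{r|U|}{|V|\log s}}-\frac{sr^2}{a|V|}.
\]
\end{proposition}
\begin{proof}
We may assume $|V|\leq r|U|$, since otherwise the right side is less than $1$. We first prove that
\begin{equation}\label{eqkey}
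\varrho a\leq4\mu+2\sqrt{\frac{M\mu(\log s+4)}{|V|}}.
\end{equation}
For this we may assume $\varrho a>4\mu$.

Choose a non-singular square submatrix of $\Delta\cM$ of order $\rk\cM$, and let $T\in\Z\setminus\{0\}$ be its determinant. If an integer square matrix has corank $m$ modulo $p$, then $p^m$ divides its determinant. So Theorem \ref{thmodp} and Proposition \ref{propheight} give, for large $D$,
\[
|V|\Big(\frac{aD}{2}-N\Big)\sum_{\substack{p\in\cP\\2N<p\leq aD/2}}\log p\;\leq\;\log|T|\;\leq\;MDN(\log s+4).
\]
Let $X\to\infty$ along a sequence realizing the upper density $\varrho$, and take $D=\lceil2X/a\rceil$. Since $N\sim\mu D$, the prime number theorem shows that the sum over $p$ is at least $(\varrho a/2-2\mu+o(1))D$. Dividing by $D^2$ and passing to the limit, we get
\[
|V|\Big(\frac{\varrho a}{2}-2\mu\Big)^2\leq|V|\Big(\frac a2-\mu\Big)\Big(\frac{\varrho a}{2}-2\mu\Big)\leq M\mu(\log s+4).
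\]
This proves \eqref{eqkey}.

Now substitute $\mu=M/(r|U|)$. Since $|V|\leq r|U|$ and $\log s\geq1$,
\[
\varrho a\sqrt{r|U||V|}\leq M\big(4+2\sqrt{\log s+4}\big)\leq9M\sqrt{\log s}.
\]
Dividing by $9a|V|\sqrt{\log s}$ and using the definition of $M$ gives the result.
\end{proof}

\section{Sumsets and short intervals}\label{secapp}

\subsection{Proof of the Sumset Theorem}
Put
\[
\kappa:=\frac{\sqrt{\gamma s}}{9},\qquad t:=\frac{\kappa a}{2s}.
\]
The hypothesis of Theorem \ref{thmain} says that $|V|\geq t^{-2}$. Apply Proposition \ref{propmain} with $V$ replaced by a subset of size $b$. Whenever $r^3\leq t^2b$, we get
\[
\delta_\cP(I)+2\geq\kappa\sqrt{\frac rb}-\frac{\kappa r^2}{2tb}\geq\frac\kappa2\sqrt{\frac rb}.
\]
If $t\leq1$, take $r=1$ and $b=\lceil t^{-2}\rceil\leq2t^{-2}$. This gives
\[
\delta_\cP(I)+2\geq\frac{\kappa t}{\sqrt8}=\frac{\gamma a}{162\sqrt8}\geq\frac{\gamma a}{500}.
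\]
If $t>1$, take $b=1$ and $r=\lfloor t^{2/3}\rfloor\geq t^{2/3}/2$. This gives
\[
\delta_\cP(I)+2\geq\frac{\kappa t^{1/3}}{\sqrt8}=\frac{1}{\sqrt8}\left(\frac{\gamma^2sa}{13122}\right)^{1/3}\geq\frac{(\gamma^2sa)^{1/3}}{500}.
\]
Theorem \ref{thmain} follows.\qed

\subsection{Proof of the Short Interval Theorem}
Let $U$ be the set of left endpoints of the intervals counted in Theorem \ref{thshort}. We may assume it is non-empty. Take $V=[0,H-1]$, $a=H$ and $r=1$. Every $Z(k)$ with $k\in I$ is rational, so $\delta_\cP(I)\leq1$. Proposition \ref{propmain} gives
\[
\frac\varrho9\sqrt{\frac{|U|}{H\log s}}\leq\frac{s}{H^2}+3\leq\frac{4s}{H^2},
\]
which is the stated bound on $|U|$.

For the second assertion, fix $L\geq1$ and put $H=\lceil L(s\log s)^{1/3}\rceil$. When $s$ is large we have $H\leq\sqrt s$, and every $n$ between $s/4$ and $s/2$ satisfies $h(n)\geq2H$ and $n+2H\leq s$. So at most $1296\varrho^{-2}L^{-3}s$ of these $n$ are exceptional. Since $L$ is arbitrary, the exceptional set has density zero. Finally, $k$ must be odd whenever $Z(k)$ is irrational.\qed

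\subsection{Proof of Theorem \ref{thunion}}
For (1), put $a=\lfloor H/4\rfloor$, $V=[0,a-1]$ and
\[
U=\{u:[u,u+2a-2]\subset I\}.
\]
A maximal interval of $I$ has $\ell\geq H$ elements, and it contributes $\ell-2a+2\geq\ell/2$ elements to $U$. Hence $\gamma\geq\varrho^2\eta/(2\log s)$, and the hypothesis of Theorem \ref{thmain} holds once $C$ is large. Both terms in the minimum tend to infinity with $C$, uniformly in $s$, so the additive constant in Theorem \ref{thmain} can be absorbed into $c$.

For (2), we have $\gamma a\geq\varrho^2\eta C$. Moreover $\gamma a^2|V|\geq\eta\gamma as$, and $\gamma^2sa\geq(\gamma a)^2$ because $a\leq s$. For large $C$, Theorem \ref{thmain} therefore applies and gives $\delta_\cP(I)\geq2$. So the $Z(k)$ with $k\in I$ are not all rational.\qed

\subsection{Consequences for weighted congruences}
Let $\zeta_p(k)=L_p(k,\omega^{1-k})$ be the $p$-adic zeta value, where $\omega$ is the Teichm\"uller character. For odd $k\geq3$ and $p>k+1$ we have $\zeta_p(k)\equiv B_{p-k}/k\bmod p$, by \cite[Theorem 5.11 and Corollary 5.13]{Was}. Together with \eqref{eqlow}, this turns Theorem \ref{thshort} into the following statement.

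\begin{corollary}
Let $\cP$ be a set of primes of positive upper density, and let $\varepsilon>0$. For all $n$ outside a set of density zero, there is an odd $k$ with $n\leq k\leq n+n^{1/3+\varepsilon}$ such that infinitely many $p\in\cP$ satisfy simultaneously
\[
v_p\big(H_{p-1}(k-1)\big)=1,\qquad v_p\big(H_{p-1}(k-1,1)\big)=0,\qquad\zeta_p(k)\in\Z_p^\times.
\]
For these $k$, the weighted congruence $p^{k-1}H_{p-1}(k-1)\equiv0\bmod p^k$ does not hold modulo $p^{k+1}$, and the element $[p^k\zeta_p(k)]$ of the completed ring $\hat{\cA}$ of \cite{Ros} is non-zero.
\end{corollary}

\begin{thebibliography}{99}
\bibitem{Bac} H. Bachmann, \emph{There are infinitely many non-Wolstenholme and non-Wieferich primes}, arXiv:2612.09531 (2026).

\bibitem{BR} K. Ball and T. Rivoal, \emph{Irrationalit\'e d'une infinit\'e de valeurs de la fonction z\^eta aux entiers impairs}, Invent. Math. \textbf{146} (2001), 193--207.

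\bibitem{Fis} S. Fischler, \emph{Linear independence of odd zeta values using Siegel's lemma}, arXiv:2109.10136.

\bibitem{FLSZ} S. Fischler, L. Lai, J. Sprang and W. Zudilin, \emph{Many more odd zeta values are irrational}, arXiv:2611.16156 (2026).

\bibitem{FSZ} S. Fischler, J. Sprang and W. Zudilin, \emph{Many odd zeta values are irrational}, Compos. Math. \textbf{155} (2019), 938--952.

\bibitem{KZ} M. Kaneko and D. Zagier, \emph{Finite multiple zeta values}, to appear in the Proceedings of the 17th MSJ-SI Conference on Modular Forms and Multiple Zeta Values.

\bibitem{Lai} L. Lai, \emph{The linear independence of $1$, $\zeta(3)$, and $\zeta(4)$}, arXiv:2610.06838 (2026).

\bibitem{Mat} T. Matsusaka, \emph{One of the numbers $Z_{\cA}(3)$ and $Z_{\cA}(5)$ is non-zero}, arXiv:2611.36287 (2026).

\bibitem{Ros} J. Rosen, \emph{Asymptotic relations for weighted finite multiple zeta values}, arXiv:1309.0908 (2013).

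\bibitem{Was} L. C. Washington, \emph{Introduction to cyclotomic fields}, second edition, Graduate Texts in Mathematics 83, Springer, 1997.

\bibitem{Zha} J. Zhao, \emph{Wolstenholme type theorem for multiple harmonic sums}, Int. J. Number Theory \textbf{4} (2008), 73--106.
\end{thebibliography}
\end{document}
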